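# Amenability of unitary groups in the norm topology, and extreme amenability of Aut(𝒵)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a unital C\*-algebra is strongly amenable if and only if it is nuclear and each of its nonzero quotients has a tracial state. For 𝒵-stable algebras this is also equivalent to amenability of the unitary group in the norm topology, as conjectured by Alekseev, Schmidt and Thom, and to extreme amenability of the special unitary group. An arbitrary C\*-algebra $A$ is nuclear if and only if $U_0(A\otimes\mathcal K)$ is extremely amenable. Continuous gauge groups are amenable in every dimension, which answers the $C^0$ case of a question of Carey and Grundling. We deduce that the automorphism group of the Jiang–Su algebra is extremely amenable, and that the universal minimal flow of $\mathrm{Aut}(\mathcal O_2)$ is the state space of $\mathcal O_2$.

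## 1. Introduction

A topological group is *amenable* if each of its continuous actions on a nonempty compact Hausdorff space has an invariant probability measure. It is *extremely amenable* if each such action has a fixed point. Unitary groups carry the norm topology and automorphism groups the point-norm topology.

### Previous results

**Fraïssé limits.** The Jiang–Su algebra $\mathcal Z$ [JS] is the Fraïssé limit of the prime dimension drop algebras with faithful traces [E+, Ma]. A basic question about any Fraïssé limit is whether its automorphism group is extremely amenable, since this corresponds to a Ramsey theorem for the class [KPT, MT]. The answer is yes for UHF algebras [E+]. For $\mathcal Z$ and its stably projectionless relatives $\mathcal W$ and $\mathcal Z_0$, the question is Problem 5.5 of [V].

**Unitary groups.** Nuclearity is equivalent to amenability of the unitary group in the weak topology [Pa]. For the norm topology, Alekseev, Schmidt and Thom [AST, Conjecture 1.1] conjectured that the following are equivalent for a separable unital C\*-algebra $A$.

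- (i) $A$ is nuclear and has the *QTS property*: every nonzero quotient has a tracial state.
- (ii) $A$ is *symmetrically amenable*: it has a flip-invariant bounded approximate diagonal.
- (iii) $A$ is *strongly amenable* in the sense of Johnson [Jo]: it has an approximate diagonal in the convex hull of $\{u\otimes u^*:u\text{ unitary}\}$.
- (iv) $U(A)$ is amenable.

A fifth condition in their list was shown to be strictly weaker in [O2].

It is known that (iv)⇒(iii)⇒(ii)⇔(i) [AST, O1]. The implication (ii)⇒(iii) is left open in [O1] and is described in [AST] as a long-standing conjecture. Condition (iv) was proved in [AST] for inductive limits of one-dimensional noncommutative CW complexes. For simple finite nuclear $\mathcal Z$-stable algebras, Ozawa [O2] proved amenability in the coarser uniform 2-norm topology.

**Gauge groups.** Carey and Grundling [CG] asked whether groups such as $C(X,SU(n))$ are amenable for compact manifolds $X$. This was known when $X$ is an interval or a circle [MM]; see [Pe].

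### Results

Let $A^+$ be $A$ with a new unit adjoined, and let $\chi:A^+\to\mathbb C$ be the quotient map. Put
$$U(A)=\{u\in A^+\text{ unitary}:\chi(u)=1\}.$$
For unital $A$ we identify this with the usual unitary group. Let $U_0(A)$ be its identity component, and let $SU(A)$ be the closure of the commutator subgroup of $U_0(A)$.

**Theorem A.** *Conditions (i), (ii) and (iii) are equivalent for every unital C\*-algebra.*

**Theorem B.** *Let $A$ be a C\*-algebra with $A\cong A\otimes\mathcal Z$. The following are equivalent.*

1. *$A$ is nuclear and every nonzero unital quotient of $A$ has a tracial state.*
2. *$U(A)$ is amenable.*
3. *$SU(A)$ is extremely amenable.*

No simplicity, separability or UCT assumption is made. The next theorem needs no regularity assumption at all. It answers in particular the question about $(\mathcal O_n\otimes\mathcal K)^+$ in [AST, §4.1].

**Theorem C.** *For every C\*-algebra $A$ the following are equivalent: $A$ is nuclear; $U(A\otimes\mathcal K)$ is amenable; $U_0(A\otimes\mathcal K)$ is extremely amenable.*

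**Theorem D.** *Let $X$ be a compact Hausdorff space and $K$ a compact Lie group. Then $C(X,K)$ is amenable in the uniform topology, as is the group of continuous gauge transformations of any principal $K$-bundle over $X$. Moreover, $U(A)$ is amenable for every inductive limit $A$ of type I C\*-algebras.*

Write $\overline{\mathrm{Inn}}_0(A)$ for the closure of $\mathrm{Ad}\,U_0(A)$ in $\mathrm{Aut}(A)$.

**Theorem E.**

1. *If $A$ is $\mathcal Z$-stable and satisfies the conditions of Theorem B, then $\overline{\mathrm{Inn}}_0(A)$ is extremely amenable.*
2. *If $A$ is a unital Kirchberg algebra, then the universal minimal flow of $\overline{\mathrm{Inn}}_0(A)$ is the state space $S(A)$.*
3. *Let $\mathcal D$ be strongly self-absorbing. If $\mathcal D$ is finite, for example $\mathcal D=\mathcal Z$, then $\mathrm{Aut}(\mathcal D)$ is extremely amenable. Otherwise its universal minimal flow is $S(\mathcal D)$.*
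4. *$\mathrm{Aut}(\mathcal W)$ is extremely amenable. The universal minimal flow of $\mathrm{Aut}(\mathcal Z_0)$ has two points.*

This settles all three cases of [V, Problem 5.5]. The Ramsey theorem for dimension drop algebras is Corollary 8.2. We do not prove (i)⇒(iv) for all C\*-algebras, and we do not treat the smooth topologies on gauge groups.

### Method

An approximate diagonal gives random self-adjoint elements whose distribution is almost invariant under unitary conjugation. Their exponentials are unitaries with the same property. Amenability, however, requires almost invariance under *translation*.

The main new step, Lemma 4.1, converts the first kind of invariance into the second. Conjugating the factors of a long product by slowly varying unitaries translates the product, up to an error controlled by a law of large numbers. We use a free law of large numbers for Theorem B and a classical one for Theorem D.

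The idea of combining approximate diagonals with semicircular elements in an ultrapower of $\mathcal Z$ is due to Ozawa [O2]. The use of concentration of measure to find fixed points is due to Gromov and Milman [GM].

## 2. Preliminaries

We use standard C\*-algebra theory as in [Ped, Rø]. Abelian groups are amenable. Amenability passes to open subgroups, extensions, closures of directed unions, and closures of continuous homomorphic images; see [AST, Theorem 2.5]. Extreme amenability clearly passes to closures of continuous homomorphic images.

### 2.1. Unitary groups

Let $\mathfrak{su}(A)$ be the space of self-adjoint elements on which all bounded tracial functionals vanish. By Hahn–Banach, it is the closed real span of the elements $vyv^*-y$ with $y\in A_{sa}$ and $v\in U_0(A)$.

**Lemma 2.1.** *$SU(A)$ is the closed group generated by $\{e^{ih}:h\in\mathfrak{su}(A)\}$. If $A$ is an ideal in a unital C\*-algebra $B\supseteq A^+$, then*
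$$e^{i(y+h)}e^{-iy}\in SU(A)\qquad(y\in B_{sa},\ h\in\mathfrak{su}(A)).\tag{1}$$

*Proof.* Let $G$ be the closed group so generated. Automorphisms of $A$ preserve $\mathfrak{su}(A)$, so the Lie–Trotter formula gives
$$e^{i(y+h)}e^{-iy}=\lim_N\prod_{k=0}^{N-1}e^{iky/N}e^{ih/N}e^{-iky/N}\in G.$$
Taking $y\in A_{sa}$ and $h=vyv^*-y$ shows that $U_0(A)/G$ is abelian. Conversely,
$$e^{i(vyv^*-y)}=\lim_N\big(ve^{iy/N}v^*e^{-iy/N}\big)^N\in SU(A),$$
and Lie–Trotter extends this to the closed span. ∎

**Lemma 2.2** (see [AST, O2]). *If $U(A)$ is amenable, then $A$ satisfies condition 1 of Theorem B.*

*Proof.* Let $U(A)$ act on the state space of a nonzero unital quotient. The barycentre of an invariant measure is a tracial state.

In the universal representation of $A^+$, averaging $u\mapsto uxu^*$ against an invariant mean gives a conditional expectation onto the commutant. Hence $(A^+)^{**}$ is injective, and $A$ is nuclear by the theorems of Connes and Choi–Effros. ∎

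Suppose that $A$ is $\mathcal Z$-stable. Since $\mathcal Z\cong\mathcal Z^{\otimes\infty}$ [JS], we have $A\cong A\otimes\mathcal Z^{\otimes\infty}$. Inserting an extra tensor factor in position $N$ gives isomorphisms
$$\theta_N:A\otimes\mathcal Z\to A\quad\text{with}\quad\theta_N(a\otimes1)\to a\quad(a\in A).\tag{2}$$
We write $\kappa=\chi\otimes\mathrm{id}:A^+\otimes\mathcal Z\to1\otimes\mathcal Z$.

**Lemma 2.3.** *If $A$ is $\mathcal Z$-stable, then $U(A)/U_0(A)\to K_1(A)$ is injective.*

*Proof.* For unital algebras this is Jiang's theorem [Ji]; see also [CGSTW, §4]. In general, if $[u]=0$, that theorem gives a unitary path $u_t$ from $u\otimes1$ to $1$ in $A^+\otimes\mathcal Z$. Then $u_t\kappa(u_t)^*$ is such a path in $U(A\otimes\mathcal Z)$. Now apply (2). ∎

### 2.2. Approximate diagonals

Let $B$ be a unital C\*-algebra. For a finite tuple $x=(x_k)$ in $B$, put
$$\Delta(x)=\sum_kx_k^*\otimes x_k,\qquad \eta_x(b)=\sum_kx_k^*bx_k,\qquad |x|=\|\eta_x(1)\|^{1/2}.$$
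We measure $\Delta(x)$ in the projective tensor norm $\|\cdot\|_\wedge$. Note that
$$\|\eta_x(b)-\eta_y(b)\|\le\|b\|\,\|\Delta(x)-\Delta(y)\|_\wedge .$$
Elements of $B$ multiply tuples entrywise, and tuples may be padded with zeros. Scalar matrices act on tuples as on columns. We have $|Rx|\le\|R\||x|$, and $\Delta(Rx)=\Delta(x)$ when $R$ is unitary.

We use two known theorems.

**(H)** If $B$ is nuclear, there is a net of tuples $x$ with $\eta_x(1)=1$ and $\|\Delta(xv)-\Delta(x)\|_\wedge\to0$ for every unitary $v\in B$. This is [H, Theorem 3.1], normalized as in the proof of [O1, Theorem 2].

**(O)** If $B$ is nuclear and has the QTS property, there is a net of tuples $x$ such that $\Delta(x)$ is flip-invariant, $\sum_k\|x_k\|^2\le1$, $\eta_x(1)\to1$, and $\|\Delta(xv)-\Delta(x)\|_\wedge\to0$ for every unitary $v\in B$ [O1, Theorem 2].

Write $x^\sharp$ for the concatenated tuple $(\mathrm{Re}\,x,\mathrm{Im}\,x)$. Then $\Delta(x^\sharp)$ is the average of $\Delta(x)$ and its flip.

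**Lemma 2.4.** *Let $B$ be nuclear with the QTS property. There is a net of tuples $a$ of self-adjoint elements, with $\sum_ka_k^2=1$ and $\|\Delta(a)\|_\wedge\le2$, such that:*

- *(a) for every unitary $v$, the distances from $\Delta(a)$ to $\Delta(av)$, $\Delta(va)$ and $\Delta(vav^*)$ tend to $0$;*
- *(b) $\eta_a(h)\to0$ for all $h\in\mathfrak{su}(B)$;*
- *(c) $[\eta_a(b),b']\to0$ for all $b,b'\in B$.*

*Proof.* Take $x$ from (O), so that $\Delta(x^\sharp)=\Delta(x)$. Let $a$ be $x^\sharp$ with the extra entry $(1-\eta_x(1))^{1/2}$, whose norm tends to $0$. This gives the claim about $\Delta(av)$. The rest of (a) follows because $\Delta(va)$ is the flip of $\Delta(av^*)$, and $\Delta(vav^*)=v\cdot\Delta(va)\cdot v^*$.

Since $\eta_a(v^*yv)=\eta_{va}(y)$, we get $\eta_a(v^*yv-y)\to0$. The maps $\eta_a$ are contractions, so (b) follows. Finally, $v^*\eta_a(b)v=\eta_{av}(b)$ gives (c). ∎

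The next lemma is a variant of an argument going back to Kishimoto and Sakai; compare [O2, §2].

**Lemma 2.5.** *Suppose $\|\Delta(x)-\Delta(y)\|_\wedge<\delta^2$. For all large $n$, after padding $x$ and $y$ to length $n$, there is $R\in SU(n)$ with $|Rx-y|\le2\delta$. If all entries of $x$ and $y$ are self-adjoint, one can take $R\in SO(n)$.*

*Proof.* Pad $x$ and $y$ to the same length. Write $\Delta(x)-\Delta(y)=\sum_kb_k^*\otimes c_k$ with $\|b_k\|=\|c_k\|$ and $\sum_k\|b_k\|^2<\delta^2$. This tensor is fixed by the conjugate-linear involution $b^*\otimes c\mapsto c^*\otimes b$. It therefore equals $\Delta(p)-\Delta(q)$, where $p=(b+c)/2$ and $q=(b-c)/2$. We have $|p|,|q|\le\delta$.

Now $\Delta(x,q)=\Delta(y,p)$. So for every bounded functional $f$ on $B$, the scalar vectors $f(x,q)$ and $f(y,p)$ have the same Euclidean length. Thus $f(x,q)\mapsto f(y,p)$ is a well-defined linear isometry between subspaces. Extend it to a unitary matrix $R$. Then $R(x,q)=(y,p)$, and
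$$|R(x,0)-(y,0)|\le|p|+|q|\le2\delta.$$
One further zero coordinate lets us arrange $\det R=1$.

In the self-adjoint case the tensor is also flip-invariant. We may therefore replace $p,q$ by $p^\sharp,q^\sharp$, which still satisfy $|p^\sharp|,|q^\sharp|\le\delta$. Using Hermitian functionals then gives a real matrix $R$. ∎

### 2.3. A fixed point criterion

Let $G$ be a subgroup of a unitary group, and let $E\subset G$ be finite. An *$(E,\varepsilon)$-model* consists of a probability space $\Omega$, a measurable map $W:\Omega\to G$, and measure-preserving maps $T_u:\Omega\to\Omega$ for $u\in E$, such that
$$\mathbb P\Big(\max_{u\in E}\|uW-W\circ T_u\|>\varepsilon\Big)\le\varepsilon.$$
We give $SO(n)^m$ and $SU(n)^m$ Haar measure and the metric $\max_j\|O_j-O_j'\|$.

**Lemma 2.6.** *Let $\Sigma$ generate a dense subgroup of $G$.*

- *(a) If there is an $(E,\varepsilon)$-model for every finite $E\subset\Sigma$ and every $\varepsilon>0$, then $G$ is amenable.*
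- *(b) Suppose that for all such $E$ and $\varepsilon$ there are $m$ and $L$ with the following property. For arbitrarily large $n$ there is an $(E,\varepsilon)$-model on $SO(n)^m$ or $SU(n)^m$ in which $W$ is $L$-Lipschitz. Then $G$ is extremely amenable.*

*Proof.* Let $G$ act continuously on a compact space $X$, and fix $x\in X$. For $f\in C(X,\mathbb R^k)$, the function $F(g)=f(gx)$ is uniformly continuous on $G$.

In (a), it follows that any weak\* cluster point of the laws of $Wx$, as $E$ increases and $\varepsilon\to0$, is $\Sigma$-invariant. It is then $G$-invariant.

For (b), fix $f$, $E$ and $\delta>0$. Choose $\varepsilon<1/2$ such that $\|g-g'\|\le\varepsilon$ implies $|F(g)-F(g')|\le\delta$.

For fixed $m$, the groups $SO(n)^m$ and $SU(n)^m$ form Lévy families in the unnormalized Hilbert–Schmidt metric [GM], and hence in our smaller metric. This means that functions with a fixed modulus of continuity concentrate around constants as $n\to\infty$. So for large $n$ there is $y\in\mathbb R^k$ with
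$$\mathbb P\big(|F\circ W-y|>\delta\big)<\frac1{2(|E|+1)}.$$

Consequently there is $\omega$ such that $F(W(\omega))$ and all $F(W(T_u\omega))$ are within $\delta$ of $y$, and $\|uW(\omega)-W(T_u\omega)\|\le\varepsilon$ for all $u\in E$. The point $z=W(\omega)x$ satisfies $|f(uz)-f(z)|\le3\delta$ for $u\in E$. By compactness, some point of $X$ is fixed by $\Sigma$, and hence by $G$. ∎

## 3. Proof of Theorem A

Only (i)⇒(iii) needs proof. Work in the Banach algebra $A\hat\otimes A^{op}$, and put $d(b)=b\otimes1-1\otimes b$. Then $d(b)Y=b\cdot Y-Y\cdot b$ for every tensor $Y$.

Let $\mathcal M$ be the closed convex hull of $\{u\otimes u^*:u\text{ unitary}\}$. It is closed under multiplication, and the multiplication map to $A$ sends it to $1$. It suffices to find $Y\in\mathcal M$ with $\|d(b)Y\|_\wedge$ small for all $b$ in a given finite set.

Take $a$ from Lemma 2.4 and write $\Delta=\Delta(a)$. By part (a) of that lemma, $\|d(b)\Delta\|_\wedge\to0$ along the net for unitary $b$, and hence for every $b$.

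For real $s$ we have $e^{is\,d(a_k)}=e^{isa_k}\otimes e^{-isa_k}$, so $\cos(s\,d(a_k))\in\mathcal M$. Also $\sum_kd(a_k)^2=2-2\Delta$. Therefore
$$\prod_k\cos(s\,d(a_k))=1+s^2(\Delta-1)+O(s^4)$$
lies in $\mathcal M$. Put $s^2=t/N$, take $N$-th powers and let $N\to\infty$. This gives
$$Y_t:=e^{t(\Delta-1)}=e^{-t}\sum_{r\ge0}\frac{t^r}{r!}\Delta^r\in\mathcal M\qquad(t>0).$$
Since $\|\Delta\|_\wedge\le2$,
$$\|d(b)Y_t\|_\wedge\le2e^{-t}\|b\|+e^{t}\|d(b)\Delta\|_\wedge .$$
Choose $t$ large, and then choose $a$ far along the net. ∎

## 4. From conjugation to translation

Let $h$ be a self-adjoint contraction and let $w_1,\dots,w_m$ be unitaries in a unital C\*-algebra. For $0\le j\le m$ put
$$V_j=w_1\cdots w_j,\qquad h_j=V_jhV_j^*,\qquad v_j=e^{i(1-j/m)h},\tag{3}$$
where $V_0=1$. We write $v_{h,j}$ for $v_j$ when $h$ varies.

**Lemma 4.1.** *If $\big\|\sum_{0\le j<r}h_j\big\|\le\beta m$ for all $r\le m$, then*
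$$\big\|e^{ih}w_1\cdots w_m-(v_1w_1v_1^*)\cdots(v_mw_mv_m^*)\big\|\le2\beta+\frac1m.$$

*Proof.* Put $g=e^{-ih/m}$, $x_j=-ih_j/m$ and $\Pi_r=e^{x_0}\cdots e^{x_{r-1}}$. We have $v_1=e^{ih}g$, $v_j^*v_{j+1}=g$ and $v_m=1$. Hence
$$(v_1w_1v_1^*)\cdots(v_mw_mv_m^*)=e^{ih}\,gw_1\,gw_2\cdots gw_m=e^{ih}\,\Pi_mV_m.$$
It remains to estimate $\|\Pi_m-1\|$.

Let $y_r=\sum_{j<r}x_j$, so that $\|y_r\|\le\beta$. Then
$$\Pi_{r+1}(1-y_{r+1})-\Pi_r(1-y_r)=\Pi_r\Big[\big(e^{x_r}(1-x_r)-1\big)-(e^{x_r}-1)y_r\Big].$$
Since $x_r$ is skew-adjoint and $\|x_r\|\le1/m$, the right side has norm at most $m^{-2}+\beta/m$. Summing over $r$ gives $\|\Pi_m(1-y_m)-1\|\le\beta+1/m$. Thus $\|\Pi_m-1\|\le2\beta+1/m$. ∎

## 5. Proof of Theorem B

The implication 2⇒1 is Lemma 2.2. For 3⇒2, note that $U_0(A)/SU(A)$ is abelian, and so is $U(A)/U_0(A)$ by Lemma 2.3.

We prove 1⇒3. Put $B=A^+$. A nonzero quotient of $B$ either has a character or is a unital quotient of $A$. So $B$ is nuclear and has the QTS property.

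### 5.1. A law of large numbers in norm

Let $\ell_{jk}$, for $j,k\in\mathbb N$, be the creation operators on the full Fock space over $\ell^2(\mathbb N^2)$. They are isometries with orthogonal ranges. Let $\mathcal C$ be the unital C\*-algebra generated by the free semicircular elements $s_{jk}=\ell_{jk}+\ell_{jk}^*$.

Represent $B$ faithfully on a Hilbert space and identify it with $B\otimes1$. For a self-adjoint $n$-tuple $a$ in $B$, put
$$L_j(a)=\sum_ka_k\otimes\ell_{jk},\qquad S_j(a)=L_j(a)+L_j(a)^*=\sum_ka_k\otimes s_{jk}.$$
Then $L_j(a)^*bL_j(a)=\eta_a(b)$ for $b\in B$. In particular,
$$\|S_j(a)\|\le2|a|.\tag{4}$$

Let $\sigma$ be the semicircle law on $[-2,2]$. Fix $c\in(0,2)$ with $\int e^{ict}d\sigma(t)=0$. Such a $c$ exists because the integral equals $J_1(2c)/c$, and the Bessel function $J_1$ has a zero at $3.83\ldots$.

**Lemma 5.1.** *Let $h\in B$ be a self-adjoint contraction. Let $a^1,\dots,a^m$ be self-adjoint $n$-tuples with $\eta_{a^j}(1)=1$ and $\|\eta_{a^j}(h)\|\le\delta$. Put $w_j=\exp(icS_j(a^j))$. Then, in the notation (3),*
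$$\Big\|\sum_{0\le j<r}h_j\Big\|\le m\delta+5\sqrt m\qquad(r\le m).$$

*Proof.* The projections $P_j=1\otimes\sum_{k\le n}\ell_{jk}\ell_{jk}^*$ are pairwise orthogonal and commute with $B$.

Fix $j$. Write $p=P_j^\perp=1-P_j$, $L=L_j(a^j)$, $S=L+L^*$ and $\eta=\eta_{a^j}$. Then $L$ is an isometry and $pL=0$.

The orthonormal polynomials of $\sigma$ satisfy $q_0=1$, $q_1=t$ and $tq_d=q_{d+1}+q_{d-1}$. By induction, $q_d(S)p=L^dp$. Moreover, $pL^{*d}hL^ep$ equals $\eta^d(h)p$ if $d=e$, and is $0$ otherwise. So for a polynomial $f=\sum_df_dq_d$,
$$pf(S)p=f_0p,\qquad pf(S)^*hf(S)p=\sum_d|f_d|^2\eta^d(h)p.$$
By uniform approximation these identities hold for all $f\in C[-2,2]$. For $f(t)=e^{\pm ict}$ we have $f_0=0$ and $\sum_d|f_d|^2=1$. Since $\|\eta^d(h)\|\le\delta$ for $d\ge1$, we obtain
$$P_j^\perp w_jP_j^\perp=0,\qquad\|P_j^\perp w_jhw_j^*P_j^\perp\|\le\delta,\qquad\|P_j^\perp w_j^*hw_jP_j^\perp\|\le\delta.\tag{5}$$

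Put $Q_j=V_{j-1}P_jV_{j-1}^*$. As $P_{j+1}\le P_j^\perp$, the first relation in (5) gives $w_jP_{j+1}w_j^*\le P_j$. Hence $Q_1\ge Q_2\ge\dots\ge Q_m$.

Let $1\le j\le m-2$. The second relation in (5) at $j$, and the third at $j+1$, give
$$\|Q_j^\perp h_jQ_j^\perp\|\le\delta,\qquad\|Q_{j+2}h_jQ_{j+2}\|\le\delta.$$
Also $h_j$ commutes with $Q_{j+1}$, so $Q_j^\perp h_jQ_{j+2}=0$. The projections $D_j=Q_j-Q_{j+2}$ therefore satisfy $\|D_j^\perp h_jD_j^\perp\|\le\delta$. Their sum telescopes, so $\sum_jD_j\le2$.

Write
$$h_j=D_j^\perp h_jD_j^\perp+D_jh_j+D_j^\perp h_jD_j.$$
For contractions $z_j$ and any set of indices in $[1,m-2]$, the Cauchy–Schwarz inequality gives
$$\Big\|\sum_jD_jz_j\Big\|\le\Big\|\sum_jD_j\Big\|^{1/2}\Big\|\sum_jz_j^*z_j\Big\|^{1/2}\le\sqrt{2m}.$$
Apply this to the second terms and to the adjoints of the third terms. The indices $j=0$ and $j=m-1$ contribute at most $2$. The total is at most $m\delta+2\sqrt{2m}+2\le m\delta+5\sqrt m$. ∎

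### 5.2. An almost invariant random unitary in $B\otimes\mathcal C$

We will apply Lemma 2.6(b) to $\Sigma=\{e^{ih}:h\in\mathfrak{su}(A),\ \|h\|\le1\}$. Fix a finite set $\mathcal H$ of contractions in $\mathfrak{su}(A)$, and fix $\varepsilon>0$. Choose $m$, and then $\delta>0$, so that
$$11/\sqrt m+10m\delta<\varepsilon.$$

By Lemma 2.4 there is a self-adjoint tuple $a$ in $B$ with $\sum_ka_k^2=1$ such that, for all $h\in\mathcal H$ and $1\le j\le m$,
$$\|\eta_a(h)\|\le\delta,\qquad\|\Delta(v_{h,j}av_{h,j}^*)-\Delta(a)\|_\wedge<\delta^2.$$
For every large $n$, Lemma 2.5 gives $R_{h,j}\in SO(n)$ with $|R_{h,j}a-v_{h,j}av_{h,j}^*|\le2\delta$.

For $\omega=(O_1,\dots,O_m)\in\Omega=SO(n)^m$, define
$$w_j(\omega)=\exp\big(icS_j(O_ja)\big),\qquad X(\omega)=w_1(\omega)\cdots w_m(\omega),\qquad T_h\omega=(O_jR_{h,j})_j.$$
Each $T_h$ preserves Haar measure. By (4) and $c<2$,
$$\|w_j(T_h\omega)-v_{h,j}w_j(\omega)v_{h,j}^*\|\le c\,\big\|S_j\big(O_j(R_{h,j}a-v_{h,j}av_{h,j}^*)\big)\big\|\le8\delta.$$
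Since $\eta_{O_ja}=\eta_a$, Lemma 5.1 lets us use Lemma 4.1 with $\beta=\delta+5/\sqrt m$. Hence, for all $\omega\in\Omega$ and $h\in\mathcal H$,
$$\|e^{ih}X(\omega)-X(T_h\omega)\|\le2\beta+\frac1m+8m\delta<\varepsilon.\tag{6}$$

### 5.3. Transfer to $SU(A)$

The algebra $\mathcal C$ has a unique tracial state, which vanishes on the $s_{jk}$. It embeds unitally in a norm ultrapower $\mathcal Z^{\mathcal U}$ [O2, Theorem 4.1]. We can therefore represent each $s_{jk}$ by a bounded sequence $(z_{jk}^\nu)_\nu$ of self-adjoint elements of $\mathcal Z$ with trace zero. Since $B$ is nuclear, the embedding induces a \*-homomorphism $B\otimes\mathcal C\to(B\otimes\mathcal Z)^{\mathcal U}$.

Keep $n$ fixed. Define $S_j^\nu$ and $X^\nu$ as above, with $z_{jk}^\nu$ in place of $s_{jk}$. The maps $X^\nu$ are equicontinuous on the compact space $\Omega$. The linear maps $M\mapsto S_j^\nu(Ma)$ on $M_n(\mathbb R)$ are uniformly bounded. So (4) and (6) hold in the limit along $\mathcal U$, uniformly on compact sets of parameters. We can thus fix $\nu$ such that $Y=X^\nu$ satisfies
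$$\|e^{ih}Y(\omega)-Y(T_h\omega)\|\le\varepsilon\qquad(\omega\in\Omega,\ h\in\mathcal H),$$
and such that $\|S_j^\nu(Ma)\|\le3\|M\|$ for all $M$ and all $j\le m$. In particular, $Y$ is $6m$-Lipschitz.

Put $W'=Y\kappa(Y)^*$. This map is $12m$-Lipschitz. Since $\kappa(e^{ih})=1$, it satisfies $\|e^{ih}W'-W'\circ T_h\|\le2\varepsilon$ everywhere.

We check that $W'$ takes values in $SU(A\otimes\mathcal Z)$. Let $\tau$ be a bounded tracial functional on $A\otimes\mathcal Z$ and let $b\in A_+$. Then $z\mapsto\tau(b\otimes z)$ is tracial, so it is a multiple of the unique trace of $\mathcal Z$. For $S=S_j^\nu(O_ja)$ it follows that $S-\kappa(S)\in\mathfrak{su}(A\otimes\mathcal Z)$. By (1),
$$e^{icS}\in SU(A\otimes\mathcal Z)\,\kappa(e^{icS}).$$
The unitaries of $B\otimes\mathcal Z$ normalize $SU(A\otimes\mathcal Z)$. Multiplying over $j$ gives $Y\in SU(A\otimes\mathcal Z)\,\kappa(Y)$, as required.

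Finally, choose $\theta_N$ in (2) with $\|\theta_N(h\otimes1)-h\|\le\varepsilon$ for $h\in\mathcal H$. Then $W=\theta_N\circ W'$ maps $SO(n)^m$ into $SU(A)$, is $12m$-Lipschitz, and satisfies $\|e^{ih}W-W\circ T_h\|\le3\varepsilon$ everywhere. Since $m$ does not depend on $n$, Lemma 2.6(b) applies. ∎

## 6. Proof of Theorem C

The quotient $U(A\otimes\mathcal K)/U_0(A\otimes\mathcal K)=K_1(A)$ is abelian. By Lemma 2.2, it suffices to show that $U_0(A\otimes\mathcal K)$ is extremely amenable when $A$ is nuclear.

Let $\Sigma$ consist of the unitaries $e^{ih}$, where $h$ is a self-adjoint contraction in some $M_d(A)$. Fix finitely many such $h$ in one $M_d(A)$, and put $B=M_d(A^+)$. Fix $m$ and $\delta>0$.

By (H) and Lemma 2.5, there is a tuple $x$ in $B$ with $\eta_x(1)=1$ such that, for all large $n$, there are $R_{h,j}\in SU(n)$ with
$$|R_{h,j}x-xv_{h,j}^*|\le2\delta\qquad(0\le j\le m).$$

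Let $N=1+(m+1)n$. Split the $N$ coordinates into one initial coordinate and blocks $0,\dots,m$ of size $n$. Let $e\in M_{N,1}(B)$ be the first coordinate column. For $\omega=(O_0,\dots,O_m)\in SU(n)^{m+1}$, let $y_j\in M_{N,1}(B)$ be the column $O_jx$ placed in block $j$. Then $e,y_0,\dots,y_m$ are isometries with orthogonal ranges. The unitary
$$Y(\omega)=ey_0^*+\sum_{j=1}^my_{j-1}y_j^*+y_me^*+\Big(1-ee^*-\sum_{j=0}^my_jy_j^*\Big)$$
permutes these ranges cyclically, and $Y^{m+2}=1$. The formula is $4(m+1)$-Lipschitz in $(y_j)_j$, and hence in $\omega$.

Replace each $y_j$ by $y_jv_{h,j}^*$ in this formula. Since $v_{h,0}=e^{ih}$ and $v_{h,m}=1$, the result differs from $(e^{ih}\oplus1)Y(\omega)$ by
$$\sum_{j=1}^my_{j-1}(e^{-ih/m}-1)y_j^*.$$
By orthogonality this has norm at most $1/m$. With $T_h\omega=(O_jR_{h,j})_j$, we conclude that
$$\|(e^{ih}\oplus1)Y(\omega)-Y(T_h\omega)\|\le\frac1m+8(m+1)\delta.$$

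Since $Y$ has finite order, it is connected to $1$ by a unitary path in $M_{Nd}(A^+)$. So $W=Y\chi(Y)^*$, with $\chi$ applied entrywise, takes values in $U_0(M_{Nd}(A))\subset U_0(A\otimes\mathcal K)$. Passing from $Y$ to $W$ at most doubles the error and the Lipschitz constant. Choose $m$ large and then $\delta$ small, and apply Lemma 2.6(b). ∎

## 7. Proof of Theorem D

**Reductions.** Any $g_1,\dots,g_k\in C(X,K)$ lie in the image of the continuous homomorphism $C(K^k,K)\to C(X,K)$ given by composition with $(g_1,\dots,g_k)$. So it suffices to treat the case where $X$ is a closed Riemannian manifold. Passing to finitely many components of $X$ and to a subgroup of finite index, we may assume that $X$ and $K$ are connected.

Embed $K$ in some $U(d)$. Let $\mathfrak s$ be the semisimple part of its Lie algebra, realized by self-adjoint matrices and equipped with the Hilbert–Schmidt norm $\|\cdot\|_2$.

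Let $G=C(X,K)$, with identity component $G_0$. The group $G/G_0=[X,K]$ is nilpotent [Wh, §X.3]. Let $G'$ be the closed subgroup generated by the $e^{ih}$ with $h\in C(X,\mathfrak s)$. It is normal, and $G_0$ is generated by $G'$ and central elements. So it suffices to prove that $G'$ is amenable. We use Lemma 2.6(a), with generators $e^{ih}$ for Lipschitz contractions $h:X\to\mathfrak s$.

**The model.** Fix finitely many such $h$. Below, $C$ denotes constants independent of $m$.

For each $m$, choose a finite partition of unity $(\psi_k)$ on $X$ such that each $\psi_k$ is $Cm^2$-Lipschitz, each support has diameter at most $Cm^{-2}$, and at most $M$ of the functions are nonzero at any point. Here $M$ is independent of $m$. Normalized tent functions centred at a maximal $m^{-2}$-separated set have these properties. Pick $x_k\in\operatorname{supp}\psi_k$.

Let the $\xi_{jk}$, for $1\le j\le m$, be independent and uniformly distributed in the unit ball of $\mathfrak s$. Put
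$$w_j(x)=\exp\Big(i\sum_k\psi_k(x)\xi_{jk}\Big),\qquad W=w_1\cdots w_m\in G'.$$
The map $T_h:\xi_{jk}\mapsto v_{h,j}(x_k)\,\xi_{jk}\,v_{h,j}(x_k)^*$ preserves the measure. Since $h$ is Lipschitz,
$$\|w_j\circ T_h-v_{h,j}w_jv_{h,j}^*\|\le Cm^{-2}.$$
These errors sum to at most $C/m$. By Lemma 4.1, it remains to prove that
$$\max_{r\le m}\ \sup_{x\in X}\Big\|\sum_{j<r}h_j(x)\Big\|\le Cm^{3/4}\tag{7}$$
with probability tending to $1$ as $m\to\infty$.

**Proof of (7).** Fix $x$, and let $\Phi=\mathbb E\,\mathrm{Ad}\,w_1(x)$, an operator on $\mathfrak s$. We claim that $\|\Phi\|\le\rho<1$, with $\rho$ independent of $x$ and $m$.

Suppose $\|\Phi y\|_2=\|y\|_2$. By strict convexity, $\mathrm{Ad}(w_1(x))y$ is almost surely constant. The law of $\sum_k\psi_k(x)\xi_{1k}$ has the whole unit ball as its support. So $y$ is central in $\mathfrak s$, and $y=0$. Thus $\|\Phi\|<1$. Now $\Phi$ depends continuously on the at most $M$ nonzero weights $\psi_k(x)$, which lie in a fixed compact simplex. This proves the claim.

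Put $y=(1-\Phi)^{-1}h(x)$, so that $\|y\|_2\le C$. Then
$$h_j(x)=\mathrm{Ad}(V_j(x))y-\mathrm{Ad}(V_{j+1}(x))y+\zeta_{j+1},$$
where the terms
$$\zeta_{j+1}=\mathrm{Ad}(V_j(x))\big(\mathrm{Ad}(w_{j+1}(x))y-\Phi y\big)$$
are uniformly bounded martingale differences. The first two terms telescope. Azuma's inequality in each coordinate gives
$$\mathbb P\Big(\Big\|\sum_{j<r}h_j(x)\Big\|>C+m^{3/4}\Big)\le Ce^{-\sqrt m/C}\qquad(r\le m).$$

Each function $x\mapsto\sum_{j<r}h_j(x)$ is $Cm^4$-Lipschitz. The space $X$ has an $m^{-4}$-net with at most $Cm^{4\dim X}$ points. A union bound over this net and over $r$ proves (7). Hence $C(X,K)$ is amenable for every compact Hausdorff $X$ and every compact Lie group $K$.

**Bundles.** For a locally compact space $Y$, let $C_0(Y,K)$ be the group of continuous maps tending to $1$ at infinity. The map $g\mapsto g\cdot g(\infty)^{-1}$ from $C(Y\cup\{\infty\},K)$ onto $C_0(Y,K)$ is Lipschitz. It commutes with left multiplication by $C_0(Y,K)$, so it pushes an invariant mean forward to an invariant mean. Thus $C_0(Y,K)$ is amenable.

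Given a principal bundle over $X$, cover $X$ by closed sets $Y_1,\dots,Y_r$ over which it is trivial. Put $X_j=Y_1\cup\dots\cup Y_j$. Restriction of gauge transformations from $X_j$ to $X_{j-1}$ is an open homomorphism, by the exponential map and Tietze's theorem. Its kernel is $C_0(Y_j\setminus X_{j-1},K)$. By induction on $j$, the gauge group is amenable.

**Type I algebras.** Let $\mathcal A$ be the class of C\*-algebras $A$ with $U(A)$ amenable. It is closed under closures of directed unions. It is closed under extensions, because $U(A)\to U(A/I)$ is open with kernel $U(I)$. By Zorn's lemma, $A\in\mathcal A$ whenever every nonzero quotient of $A$ has a nonzero ideal in $\mathcal A$.

A nonzero subhomogeneous algebra has a nonzero homogeneous ideal. By local triviality [F], it has a nonzero ideal $C_0(Y,M_d)$, whose unitary group is $C_0(Y,U(d))$. So subhomogeneous algebras lie in $\mathcal A$.

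A nonzero type I algebra $A$ contains a nonzero positive element $b$ of rank at most one in every irreducible representation [Ped, §6.1]. The ideal generated by $b$ is the closure of the directed union of the hereditary subalgebras generated by $\sum_{x\in E}xbx^*$, for finite $E\subset A^+$. These subalgebras are subhomogeneous. So type I algebras lie in $\mathcal A$. Quotients of type I algebras are type I, so their inductive limits lie in $\mathcal A$ as well. ∎

## 8. Proof of Theorem E

### 8.1. Part 1

Let $h\in A_{sa}$, and apply Lemma 2.4 to $A^+$. Since $\sum_ka_k^2=1$, we have $h-\eta_a(h)\in\mathfrak{su}(A)$. By (1), $e^{ih}e^{-i\eta_a(h)}\in SU(A)$. By Lemma 2.4(c),
$$\mathrm{Ad}\big(e^{ih}e^{-i\eta_a(h)}\big)\to\mathrm{Ad}\,e^{ih}.$$
So $\mathrm{Ad}\,SU(A)$ is dense in $\overline{\mathrm{Inn}}_0(A)$, and Theorem B applies. ∎

### 8.2. Part 2

Represent the unital Kirchberg algebra $A$ irreducibly on a Hilbert space $H$. It contains no nonzero compact operators. Write $\varphi_\xi$ for the state of a unit vector $\xi$. By Glimm's lemma, every state is a weak\* limit of states $\varphi_\zeta$ with $\zeta$ orthogonal to any prescribed finite-dimensional subspace.

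We need a uniform form of the homogeneity of the pure state space. The argument is adapted from [FKK, KOS].

**Lemma 8.1.** *For every finite $E\subset U(A)$ and $\varepsilon>0$ there is a weak\* neighbourhood $\mathcal N$ of $0$ in $A^*$ with the following property. If $\xi,\xi'$ are unit vectors with $\varphi_\xi-\varphi_{\xi'}\in\mathcal N$, then there is $w\in U_0(A)$ with $w\xi=\xi'$ and $\|[w,v]\|<\varepsilon$ for all $v\in E$.*

*Proof.* Let $\delta>0$ be small. By (H), choose an $n$-tuple $x$ with $\eta_x(1)=1$ and $\|[\eta_x(b),v]\|\le\delta\|b\|$ for all $b\in A$ and $v\in E$. Put $\gamma=\delta^2/n$ and $\Gamma(\xi)=(\varphi_\xi(x_k^*x_l))_{k,l}$. Define $\mathcal N$ by the condition $\|\Gamma(\xi)-\Gamma(\xi')\|<\gamma$.

By Glimm's lemma there is a unit vector $\zeta$, orthogonal to all $x_k^*x_l\xi$ and $x_k^*x_l\xi'$, such that $\Gamma(\zeta)$ is within $\gamma$ of both $\Gamma(\xi)$ and $\Gamma(\xi')$. It suffices to move $\xi$ to $\zeta$, since the same argument moves $\xi'$ to $\zeta$.

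Define $Z_\pm:\mathbb C^n\to H$ by $Z_\pm e_k=x_k(\xi\pm\zeta)$. Then $\|Z_-^*Z_+\|=\|\Gamma(\xi)-\Gamma(\zeta)\|\le\gamma$. Put $b_0=(Z_-Z_-^*+\gamma)^{-1}Z_-Z_-^*$. Since $\|(Z_-Z_-^*+\gamma)^{-1}Z_-\|\le\gamma^{-1/2}$, we have
$$\|b_0Z_+\|\le\sqrt\gamma,\qquad\|(1-b_0)Z_-\|\le\sqrt\gamma.$$

By Kadison transitivity, choose a self-adjoint $b\in A$ with $\|b\|\le2$ that agrees with $b_0$ on the ranges of $Z_\pm$. Then
$$\|\eta_x(b)(\xi+\zeta)\|\le\sqrt{n\gamma}=\delta,\qquad\|(1-\eta_x(b))(\xi-\zeta)\|\le\delta.$$
Hence $w_0=\exp(i\pi\eta_x(b))$ satisfies $\|w_0\xi-\zeta\|\le\pi\delta$, and $\|[w_0,v]\|\le2\pi\delta$ for $v\in E$.

By Kadison transitivity again, there is a self-adjoint $y\in A$ with $e^{iy}w_0\xi=\zeta$ and $\|y\|$ at most an absolute constant times $\delta$. For small $\delta$ this proves the lemma. ∎

Let $G=\overline{\mathrm{Inn}}_0(A)$ act on $S(A)$ by $\alpha\cdot\rho=\rho\circ\alpha^{-1}$. Following the scheme of [KPT], we show that this flow is minimal and use an extremely amenable stabilizer to map it into every $G$-flow. Fix a unit vector $\xi_0$.

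**Universality.** Let $D=\{a\in A:a\xi_0=a^*\xi_0=0\}$, a hereditary subalgebra. By Kadison transitivity, $\overline{DH}=\xi_0^\perp$. So $D$ is nonzero. It is also nonunital, since otherwise $1-1_D$ would have rank one.

Thus $D$ is a nonunital Kirchberg algebra. It is $\mathcal Z$-stable, and it has no tracial states and no nonzero unital quotients. By Theorem B, $U_0(D)=SU(D)$ is extremely amenable. The stabilizer of $\xi_0$ in $U_0(A)$ is $U(D)\cap U_0(A)$. This equals $U_0(D)$ by Lemma 2.3, because $K_1(D)\to K_1(A)$ is an isomorphism.

Let $X$ be a compact $G$-space, and choose $x\in X$ fixed by $\mathrm{Ad}\,U_0(D)$. The group $U_0(A)$ acts transitively on the unit sphere of $H$. So
$$\Psi(u\xi_0)=\mathrm{Ad}(u)\,x\qquad(u\in U_0(A))$$
defines a map from the sphere to $X$, and $\Psi(w\xi)=\mathrm{Ad}(w)\Psi(\xi)$.

Elements of $G$ near the identity move all points of $X$ uniformly little. By Lemma 8.1, $\varphi_\xi\mapsto\Psi(\xi)$ is therefore well defined and weak\* uniformly continuous. The vector states are dense, so this map extends to a continuous map $S(A)\to X$. By continuity the extension is $G$-equivariant.

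**Minimality.** The orbit of $\varphi=\varphi_{\xi_0}$ is dense. So it suffices to show that $\varphi$ lies in the orbit closure of each state $\rho$.

Let $E\subset A$ be a finite set of contractions and let $\varepsilon>0$. By excision of pure states and real rank zero, there is a nonzero projection $p$ with $\|pap-\varphi(a)p\|<\varepsilon$ for $a\in E$. By pure infiniteness, $p$ dominates arbitrarily many orthogonal projections equivalent to $1-p$. So there is such a projection $q\le p$ with $\rho(q)<\varepsilon^2$.

Let $u\in U_0(A)$ be a self-adjoint unitary exchanging $q$ and $1-p$. The state $\rho'=\rho\circ\mathrm{Ad}\,u$ satisfies $\rho'(1-p)<\varepsilon^2$. By Cauchy–Schwarz, $|\rho'(a)-\varphi(a)|\le3\varepsilon+\varepsilon^2$ for $a\in E$. ∎

### 8.3. Parts 3 and 4

A strongly self-absorbing algebra $\mathcal D$ is simple and nuclear, and is either purely infinite or stably finite with a unique trace [TW]. It is $\mathcal Z$-stable [Wi]. Its unital endomorphisms are approximately inner, and it has an asymptotically central sequence of unital endomorphisms $\phi_n$ [TW].

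For a unitary $u\in\mathcal D$, the unitary $u\phi_n(u)^*$ has trivial $K_1$-class. It lies in $U_0(\mathcal D)$ by Lemma 2.3, and $\mathrm{Ad}(u\phi_n(u)^*)\to\mathrm{Ad}\,u$. So $\mathrm{Aut}(\mathcal D)=\overline{\mathrm{Inn}}_0(\mathcal D)$, and part 3 follows from parts 1 and 2.

The algebras $\mathcal W$ and $\mathcal Z_0$ are simple, nonunital, nuclear and $\mathcal Z$-stable, with $K_1=0$. Their unitary groups are connected by Lemma 2.3. By part 1, their groups of approximately inner automorphisms are extremely amenable.

Every automorphism of $\mathcal W$ is approximately inner [Ja, Ro]. An automorphism of $\mathcal Z_0$ is approximately inner exactly when it acts trivially on $K_0(\mathcal Z_0)=\mathbb Z$, and some automorphism acts by $-1$. These facts follow from Robert's classification [Ro]; see also [CDS]. So $\mathrm{Aut}(\mathcal Z_0)$ has an extremely amenable closed normal subgroup of index two. Its minimal flows are therefore those of $\mathbb Z/2$. ∎

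### 8.4. The Ramsey theorem

Let $\mathscr K_{\mathcal Z}$ be the Fraïssé category of [Ma]. Its objects are the prime dimension drop algebras with faithful tracial states. Write $\mathrm{Emb}(A,B)$ for the set of trace-preserving unital embeddings. For finite $F\subset A$, put $d_F(\alpha,\alpha')=\max_{a\in F}\|\alpha(a)-\alpha'(a)\|$.

**Corollary 8.2.** *Let $A,B\in\mathscr K_{\mathcal Z}$, let $F\subset A$ and $P\subset\mathrm{Emb}(A,B)$ be finite, and let $\varepsilon>0$. There is $C\in\mathscr K_{\mathcal Z}$ with the following property. For every 1-Lipschitz function $f:(\mathrm{Emb}(A,C),d_F)\to[0,1]$ there is $\beta\in\mathrm{Emb}(B,C)$ such that $f$ has oscillation less than $\varepsilon$ on $\beta\circ P$.*

*Proof.* Start the Fraïssé construction at $B$ [Ma, §3]. This writes $\mathcal Z$ as the closure of an increasing union of objects $B=C_1\subset C_2\subset\cdots$.

Suppose each $C_k$ carries a function $f_k$ for which the conclusion fails. Identify embeddings with their restrictions to $F$, and extend $f_k$ to a 1-Lipschitz function $\mathcal Z^F\to[0,1]$. Let $f$ be the pointwise limit along a free ultrafilter.

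The 1-Lipschitz functions $\mathcal Z^F\to[0,1]$ form a compact $\mathrm{Aut}(\mathcal Z)$-space under pointwise convergence. By Theorem E, the orbit closure of $f$ contains an invariant function. That function is constant on $P$, by approximate homogeneity of the Fraïssé limit. Hence $f$ has oscillation less than $\varepsilon$ on $\alpha\circ P$ for some automorphism $\alpha$.

Automorphisms of $\mathcal Z$ are approximately inner, so we may take $\alpha=\mathrm{Ad}\,u$ with $u$ in some $C_k$. Then some $f_l$ with $l\ge k$ has oscillation less than $\varepsilon$ on $\mathrm{Ad}\,u\circ P$. This contradicts the choice of $f_l$. ∎

## References

- [AST] V. Alekseev, M. Schmidt, A. Thom, *Amenability for unitary groups of C\*-algebras*, arXiv:2305.13181.
- [CDS] J. Castillejos, B. Debets, G. Szabó, *A homotopy rigidity theorem for $\mathcal Z_0$-stable C\*-algebras*, arXiv:2505.04857.
- [CG] A. Carey, H. Grundling, *On the problem of the amenability of the gauge group*, Lett. Math. Phys. 68 (2004).
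- [CGSTW] J. Carrión, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, *Classifying \*-homomorphisms I: Unital simple nuclear C\*-algebras*, arXiv:2307.06480.
- [E+] C. Eagle, I. Farah, B. Hart, B. Kadets, V. Kalashnyk, M. Lupini, *Fraïssé limits of C\*-algebras*, J. Symb. Log. 81 (2016).
- [F] J. M. G. Fell, *The structure of algebras of operator fields*, Acta Math. 106 (1961).
- [FKK] H. Futamura, N. Kataoka, A. Kishimoto, *Homogeneity of the pure state space for separable C\*-algebras*, Internat. J. Math. 12 (2001).
- [GM] M. Gromov, V. Milman, *A topological application of the isoperimetric inequality*, Amer. J. Math. 105 (1983).
- [H] U. Haagerup, *All nuclear C\*-algebras are amenable*, Invent. Math. 74 (1983).
- [Ja] B. Jacelon, *A simple, monotracial, stably projectionless C\*-algebra*, J. Lond. Math. Soc. 87 (2013).
- [Ji] X. Jiang, *Nonstable K-theory for $\mathcal Z$-stable C\*-algebras*, arXiv:math/9707228.
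- [Jo] B. E. Johnson, *Cohomology in Banach algebras*, Mem. Amer. Math. Soc. 127 (1972).
- [JS] X. Jiang, H. Su, *On a simple unital projectionless C\*-algebra*, Amer. J. Math. 121 (1999).
- [KOS] A. Kishimoto, N. Ozawa, S. Sakai, *Homogeneity of the pure state space of a separable C\*-algebra*, Canad. Math. Bull. 46 (2003).
- [KPT] A. Kechris, V. Pestov, S. Todorcevic, *Fraïssé limits, Ramsey theory, and topological dynamics of automorphism groups*, Geom. Funct. Anal. 15 (2005).
- [Ma] S. Masumoto, *A Fraïssé theoretic approach to the Jiang–Su algebra*, arXiv:1612.00646.
- [MM] M.-P. Malliavin, P. Malliavin, *Integration on loop group III. Asymptotic Peter–Weyl orthogonality*, J. Funct. Anal. 108 (1992).
- [MT] J. Melleray, T. Tsankov, *Extremely amenable groups via continuous logic*, arXiv:1404.4590.
- [O1] N. Ozawa, *Dixmier approximation and symmetric amenability for C\*-algebras*, J. Math. Sci. Univ. Tokyo 20 (2013); arXiv:1304.3523.
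- [O2] N. Ozawa, *Amenability for unitary groups of simple monotracial C\*-algebras*, arXiv:2307.08267.
- [Pa] A. Paterson, *Nuclear C\*-algebras have amenable unitary groups*, Proc. Amer. Math. Soc. 114 (1992).
- [Pe] V. Pestov, *Amenability of finite energy path and loop groups*, arXiv:2307.00403.
- [Ped] G. K. Pedersen, *C\*-algebras and their automorphism groups*, Academic Press, 1979.
- [Ro] L. Robert, *Classification of inductive limits of 1-dimensional NCCW complexes*, Adv. Math. 231 (2012).
- [Rø] M. Rørdam, *Classification of nuclear, simple C\*-algebras*, Encyclopaedia Math. Sci. 126, Springer, 2002.
- [TW] A. Toms, W. Winter, *Strongly self-absorbing C\*-algebras*, Trans. Amer. Math. Soc. 359 (2007).
- [V] A. Vignati, *Fraïssé theory in operator algebras*, arXiv:2209.03442.
- [Wh] G. W. Whitehead, *Elements of homotopy theory*, Springer, 1978.
- [Wi] W. Winter, *Strongly self-absorbing C\*-algebras are $\mathcal Z$-stable*, J. Noncommut. Geom. 5 (2011).
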